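# Special subvarieties contained in families of cyclic covers of the projective line

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of cyclic covers of $\mathbb P^1$ with prescribed local monodromies defines a subvariety $Z$ of $\mathcal A_g$. Moonen showed that $Z$ is special in exactly twenty cases. We determine when $Z$ *contains* a special subvariety of positive dimension that meets the open Torelli locus. This happens for exactly twenty-nine families, all of genus at most $7$. Every other family contains only finitely many Jacobians of CM type.

Mathematics Subject Classification: 11G15, 14H40, 14G35

Keywords and Phrases: Coleman–Oort conjecture, cyclic covers, Shimura curves

## Introduction

**(0.1)** The Coleman–Oort conjecture predicts that, in large genus, no special subvariety of $\mathcal A_g$ of positive dimension lies in the Torelli locus and contains the Jacobian of a smooth curve. The known exceptions have $g\le7$, and the first ones came from the curves
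$$y^m=(x-t_1)^{a_1}\cdots(x-t_N)^{a_N};$$
see [dJN] and [Ro]. Fix the datum $(m,N,a)$, with $N\ge4$, and let the $t_i$ vary. Let $Z^\circ\subset\mathcal A_g$ be the set of Jacobians so obtained, and $Z$ its closure. Moonen [Mo10] proved that $Z$ is special for exactly twenty data.

**(0.2)** For $N\ge5$ this does not decide whether the family has infinitely many CM fibres, because a non-special $Z$ may contain smaller special subvarieties. The extensions to other Galois groups in [FGP] and [CGP] also concern whole families.

For subvarieties, Chen, Lu and Zuo [CLZ], building on [LZ], proved the conjecture in genus $g\ge8$ for the curves $y^m=F(x)$ with $F$ separable. These are the data in which all $a_i$, with at most one exception, are equal. A recent preprint of J. Chen [Ch] treats arbitrary curves of genus $g\ge1000$. It also obtains $g\le21$ for Shimura curves whose lift to the moduli of curves is unramified. We settle the question for every cyclic datum in every genus.

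**(0.3)** *Main theorem. — For a datum $(m,N,a)$ with $N\ge4$ the following are equivalent.*

(i) *$Z$ contains a special subvariety of positive dimension that meets $Z^\circ$.*

(ii) *$Z^\circ$ contains infinitely many CM points.*

(iii) *$Z$ contains a totally geodesic subvariety of positive dimension that meets $Z^\circ$.*

(iv) *The datum is equivalent to one of Moonen's twenty data or to one of the nine data in Table 1.*

**(0.4)** In particular, for each $g\ge8$ only finitely many curves of genus $g$ are cyclic covers of $\mathbb P^1$ and have a CM Jacobian. The bound $8$ is optimal.

Below this bound the answer depends on the datum. For $m=3$ and $a=(1,1,1,2,2,2)$ we get a hypersurface in a special subvariety of $\mathcal A_4$, yet $Z^\circ$ has only finitely many CM points. For $m=6$ and $a=(2,2,2,3,3,3,3)$ the genus is $7$, and there are infinitely many.

We do not list all special subvarieties inside the twenty-nine families, and we do not treat non-cyclic groups.

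**(0.5)** We use Moonen's theorem for $N=4$, and otherwise argue over $\mathbb C$. The problem reduces to totally geodesic curves. Along such a curve the branch points must collide, and the explicit form of the period map severely limits the possible collisions. The remaining configurations violate the orbifold Bogomolov–Miyaoka–Yau inequality.

Several ideas are borrowed. The reduction to curves follows [CLZ] and [Mo22]. Wedge products of flat forms are used in [CLZ], and the comparison of the Arakelov equality with a Miyaoka–Yau inequality goes back to [LZ]. The rank one property of the period block across a node appears in [Ch, Lemma 3.1], and that paper also uses intersection numbers of Betti forms. Our proof does not depend on the results of [Ch] or [CLZ].

**(0.6)** Section 1 recalls the structure of totally geodesic curves. Section 2 introduces the families and the examples. Sections 3 and 4 contain the local and the global tools. In Section 5 we determine the degenerations of a minimal counterexample, and in Section 6 we derive a contradiction.

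**(0.7)** *Notation.* We write $\langle x\rangle$ for the fractional part of $x$, and $x_+=\max(x,0)$. The representative of $c\bmod m$ in $\{0,\dots,m-1\}$ is $[c]$. A datum is often written $(m;a)$, with exponents denoting repeated entries.

## 1. Preliminaries on totally geodesic subvarieties

**(1.1)** We view $\mathcal A_g$ as a stack over $\mathbb C$. A closed irreducible algebraic subvariety $Y$ is *totally geodesic* if it is the image of a totally geodesic submanifold $D$ of Siegel space. By [Mo98, Section 4], $D$ is then the symmetric domain of a semisimple $\mathbb Q$-subgroup $H\subset\mathrm{Sp}_{2g}$, and $Y$ is the image of an arithmetic quotient $\Gamma\backslash D$. Moreover, $Y$ is special if and only if it contains a CM point.

**(1.2)** Let $Y$ be a curve and put $Y'=\Gamma\backslash D$, with $\Gamma$ sufficiently small. By [Sat], in a suitable real symplectic basis the period map is $\tau\mapsto\mathrm{diag}(\tau 1_r,\sqrt{-1}\,1_{g-r})$. So the variation of Hodge structure is $(\mathbb L\otimes\mathbb W)\oplus\mathbb U$, where $\mathbb L$ is the standard variation of rank two and $\mathbb W,\mathbb U$ are unitary; see also [VZ]. A non-constant isogeny factor has the same form, and hence again traces a totally geodesic curve. We use three consequences.

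(a) The Hodge bundle is $(\mathcal L\otimes\mathbb W)\oplus F$, where $F$ is flat and is the kernel of the Higgs field. On the completion of $Y'$ we have $2\deg\mathcal L=-e(Y')$.

(b) Near a point $0\in Y'$, the space $H^{1,0}$ is the graph of $z\cdot\Pi$, where $z$ is a local coordinate and $\Pi\colon H_0^{1,0}\to H_0^{0,1}$ is constant.

(c) Near a cusp, $H^{1,0}$ is exactly the nilpotent orbit $\exp(\tau\mathcal N)F_\infty$, where $\mathcal N$ is a multiple of the logarithm of the monodromy.

## 2. The families and the examples

**(2.1)** A *datum* consists of nonzero elements $a_1,\dots,a_N$ of $G=\mathbb Z/m\mathbb Z$ that generate $G$ and have sum zero. Data are *equivalent* if they differ by a permutation and multiplication by a unit.

For $g\ge2$ the map from $M_{0,N}$ to the locus of indecomposable polarized abelian varieties is finite, with image $Z^\circ$. Hence $Z\setminus Z^\circ$ is the decomposable part of $Z$. Since $M_{0,N}$ is affine, $Z^\circ$ contains no complete curve.

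**(2.2)** For $\chi\in G$ put $\mu_i=\mu_i(\chi)=\langle\chi a_i/m\rangle$ and $\mu_I=\sum_{i\in I}\mu_i$. The *support* of $\chi$ is the set of $i$ with $\mu_i\ne0$. We call $\chi$ *faithful* if it is a unit. For $\chi\neq0$ put
$$p=p(\chi)=-1+\sum_i\mu_i,\qquad q=p(-\chi).$$
The support has $p+q+2$ elements.

Let $\varphi_\chi=\prod(x-t_i)^{-\mu_i}$. The forms $P\varphi_\chi\,dx$ with $\deg P<p$ make up an eigenspace $E_\chi$ of the Hodge bundle [Mo10, Section 2]. Along a one-parameter family, the Higgs field pairs $E_\chi$ with $E_{-\chi}$. Up to a nonzero constant it is
$$\theta(P,Q)=\sum_i \dot t_i\,\frac{P(t_i)Q(t_i)}{f'(t_i)},\qquad f=\prod_i(x-t_i),\tag{2.2.1}$$
where $i$ runs over the support. This is the value of the quadratic differential $PQ\,dx^2/f$ on the tangent vector. If $p,q\ge1$, these differentials span the cotangent space of the moduli space of the points in the support.

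**(2.3)** *The examples.* By [Mo10, Theorem 3.6], $Z$ is special exactly for the following data.

- For $N=4$: $(2;1^4)$, $(3;1^2,2^2)$, $(4;1,2^2,3)$, $(4;1^4)$, $(5;1,3^3)$, $(6;2,3^2,4)$, $(6;1,3,4^2)$, $(6;1^3,3)$, $(6;1^2,2^2)$, $(7;2,4^3)$, $(8;2,4,5^2)$, $(9;3,5^3)$, $(10;3,5,6^2)$, $(12;4,6,7^2)$.
- For $N\ge5$: $(2;1^6)$, $(3;1^4,2)$, $(3;1^6)$, $(4;1^2,2^3)$, $(5;2^5)$, $(6;2^3,3^2)$.

Let $\mathscr L$ consist of these twenty data and the nine in Table 1.

| genus | datum | special subvariety contained in $Z$ |
|---|---|---|
| 3 | $(2;1^8)$ | $Z(4;1^2,2^3)$ |
| 4 | $(2;1^{10})$ | $Y_4$ |
| 4 | $(4;1,3,2^4)$ | $Y_4$ |
| 5 | $(2;1^{12})$ | $Y_5$ |
| 5 | $(4;1^2,2^5)$ | $Y_5$ |
| 5 | $(6;2,4,3^4)$ | $Y_5$ |
| 5 | $(4;1^4,2^2)$ | $Z(8;2,4,5^2)$ |
| 7 | $(6;1^2,2^2,3^2)$ | $Z(12;4,6,7^2)$ |
| 7 | $(6;2^3,3^4)$ | $Y_7$ |

**Table 1: non-special families that contain a special subvariety**

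The curves $Y_4,Y_5,Y_7$ are the families (36), (39), (40) of [FGP]. They consist of Galois covers of $\mathbb P^1$ with groups $Q_8$, $\mathbb Z/3\rtimes\mathbb Z/4$, $\mathrm{SL}_2(\mathbb F_3)$ and branching orders $(2,4,4,4)$, $(2,3,4,4)$, $(2,3,3,3)$. By the Chevalley–Weil formula, $H^0(\Omega^1)$ contains the quaternionic representation of dimension two twice, and no other constituent occurs together with its dual. The invariants in $\mathrm{Sym}^2H^0(\Omega^1)$ therefore have dimension one, so each family is a special curve of PEL type.

Each inclusion in the table comes from restricting the group action to a cyclic subgroup of order $m$. Counting fixed points shows that the quotient is rational and gives the stated datum. Thus (iv) implies (i) in (0.3). Conditions (i) and (ii) are equivalent by the André–Oort theorem [Ts] and the density of CM points, and (i) implies (iii). It remains to show that (iii) implies (iv).

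**(2.4)** *Lemma. — If (iii) holds, then $Z$ contains a totally geodesic curve that meets $Z^\circ$. If moreover $N=4$, the datum is in $\mathscr L$.*

*Proof.* We may assume $g\ge2$. Take $Y$ as in (iii), of minimal dimension. Then $H^{\rm ad}$ may be taken $\mathbb Q$-simple, since otherwise a general fibre of a projection would be smaller.

Suppose $\dim Y\ge2$. The decomposable locus is a finite union of special subvarieties, so the components of $Y\setminus Z^\circ$ are totally geodesic. Each has Hecke translates under $H(\mathbb Q)$ that meet $Z^\circ$, so by minimality they are points. The Baily–Borel boundary of $\Gamma\backslash D$ has codimension at least two. Hence $Y\cap Z^\circ$ contains a complete curve, contradicting (2.1).

If $N=4$ then $Y=Z$, and by Moonen's theorem it suffices to find a CM point on $Z$. The components of a degenerate fibre are cyclic covers with at most three branch points, so their Jacobians are of CM type. A degenerate fibre of compact type therefore gives a CM point. Otherwise $Y$ has a cusp, and by [VZ] the family is isogenous to $E^r\times A_0$ with $E$ a varying elliptic curve and $A_0$ constant. As $A_0$ is isogenous to the abelian part of the degenerate Jacobian, we again find CM points. ∎

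## 3. Local restrictions on a totally geodesic curve

**(3.1)** From now on $N\ge5$, and $Y\subset Z$ is a totally geodesic curve that meets $Z^\circ$. Let $\mathcal H$ be the smooth stack of admissible covers of compact type with the given datum [ACV]. The map $\mathcal H\to\mathcal A_g$ is proper and representable. Let $B^\circ$ be the normalization of a curve in $Y'\times_{\mathcal A_g}\mathcal H$ that dominates $Y'$, and let $B$ be its smooth completion.

The points of $B\setminus B^\circ$ are the *cusps*. In local arguments and in computing degrees, we freely pass to a cover of $B$ over which the admissible covers extend across the cusps.

Let $\ell$ be the degree of $\mathcal L$ on $B$. Let $r_\chi=r_{-\chi}$ be the rank of $\theta$ on $E_\chi$, and $F_\chi$ its kernel. By (1.2)(a), $F_\chi$ is flat and
$$\deg E_\chi=r_\chi\ell.\tag{3.1.1}$$
We say that a set of indices *moves* if the corresponding configuration of points, taken modulo $\mathrm{PGL}_2$, is non-constant on $B$.

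Locally over $B$, a flat section $\omega$ of $F_\chi$ has constant periods. It therefore lifts to a closed holomorphic eigenform $\tilde\omega$ on the total space. For a flat section $\omega'$ of $F_{-\chi}$ we have
$$\tilde\omega\wedge\tilde\omega'=0,\tag{3.1.2}$$
because this form is $G$-invariant and the quotient curves are rational.

**(3.2)** *Lemma. — Suppose $p,q\ge1$ and the support of $\chi$ moves.*

(i) *Either $r_\chi=\min(p,q)$, or $p=q=r_\chi+1\ge2$.*

(ii) *If, in some coordinate, only $k$ points of the support are non-constant, then the support has at most $2k+2$ elements.*

*Proof.* (i) By (2.2), $\theta$ is a nonzero Hankel form. Suppose its rank $r_\chi$ is less than $\min(p,q)$. By Sylvester's theorem [IK, Section 1.3], its two kernels consist of the multiples of one binary form of degree $r_\chi$. By (3.1.2), all the forms $\tilde\omega$ define the same foliation, and their ratios are first integrals.

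Suppose $p\ge r_\chi+2$. The ratios coming from $F_\chi$ define a map of rank one, which on each fibre is a Veronese embedding of the $x$-line. Its image is thus a fixed rational curve, and we may choose $x$ to be a first integral. Then $\tilde\omega=v\,dx$, and closedness shows that $v$ is independent of the parameter. So its branch points are constant, a contradiction. The same argument applies to $q$.

(ii) Otherwise $p+q\ge2k+1$, and we may assume $p\ge k+1$. Let $R=\prod(x-t_i)$, the product over the $k$ non-constant points. Let $P$ have constant coefficients and degree less than $p-k$. By (2.2.1), $PR\varphi_\chi dx$ lies in $F_\chi$. Hence so does its derivative, the holomorphic form
$$-P\sum_i(1-\mu_i)\,\dot t_i\,\frac{R}{x-t_i}\,\varphi_\chi dx .$$
Therefore $\sum_i(1-\mu_i)\dot t_i^{\,2}(PQR'/f')(t_i)=0$ whenever $\deg Q<q$. The products $PQ$ span the polynomials of degree at most $p+q-2-k\ge k-1$. So every $\dot t_i$ vanishes, a contradiction. ∎

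**(3.3)** Consider a point $b\in B$ at which the stable $N$-pointed rational curve is reducible. An edge $e$ of its dual tree divides the indices into two *sides* $I,I'$, each with at least two elements. We say that the partition $I|I'$ *occurs* at $b$, and we describe a side by listing its entries $a_i$. Let $k_e$ be the thickness of the node, and let $h=h_e$ be the order of $a_I=\sum_{i\in I}a_i$.

A non-constant cross-ratio takes each of the values $0,1,\infty$. Hence a set of indices moves if and only if some occurring partition has two of its elements on each side. If four indices move, each of their three splittings into pairs is induced by an occurring partition.

Write the admissible cover at $b$ as $C_I\cup C_{I'}$, and put
$$\alpha=\mu_I(\chi),\qquad \beta=\mu_{I'}(-\chi).$$
Then $\alpha\equiv\beta\bmod\mathbb Z$. The $\chi$-eigenspace of $H^0(C_I,\omega_{C_I})$ has dimension $(\lceil\alpha\rceil-1)_+$.

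If $b\in B^\circ$, the graph formed by the connected components of $C_I$ and $C_{I'}$ is a tree. It has a leaf, so the entries of one side generate $\langle a_I\rangle$. In particular $h\ge2$. Every irreducible component then has at least three branch points, and so has positive genus.

If $b$ is a cusp, then $r_\chi$ is the rank of $\mathcal N$ on the $\chi$-eigenspace. Computing the homology of the dual graph gives, for $\chi\neq0$,
$$r_\chi=\#\{\text{edges with }\chi a_I=0\}-\#\{\text{vertices where }\chi\text{ kills all local monodromies}\}.\tag{3.3.1}$$

**(3.4)** *Lemma. — Suppose $\alpha,\beta>0$. On a smooth fibre close to $b$, let $U'$ be the part that specializes to $C_{I'}$. The forms in $E_\chi$ that are exact on $U'$ form a space of dimension at most $(\alpha-\beta)_+$.*

*Proof.* Choose $x$ so that $t_i\to0$ for $i\in I'$ and $|t_i|\ge1$ for $i\in I$. Take for $U'$ the preimage of $|x|<3/4$. Let $f_1=\prod(x-t_i)$, the product over the $d$ points of the support that lie in $I'$. Since $p-(d-1)=\alpha-\beta$, it suffices to show that $P\varphi_\chi dx$ is not exact when $P\ne0$ and $\deg P<d-1$.

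A primitive in the $\chi$-eigenspace has the form $vf_1\prod_{I'}(x-t_i)^{-\mu_i}$, with $v$ holomorphic on the disc. After rescaling $v$, we get
$$P\cdot\prod_{i\in I}(1-x/t_i)^{-\mu_i}=f_1v'+v\sum_{f_1(t_i)=0}(1-\mu_i)\frac{f_1}{x-t_i}.$$
Suppose there are solutions on a sequence of fibres tending to $b$. Normalize them by $\max(\|P\|,\sup_{|x|\le1/4}|v|)=1$. The differential equation bounds $v$ on $|x|\le1/2$. So a subsequence converges to a nonzero solution $(P,v)$ of
$$P\cdot(\text{unit})=x^{d-1}(xv'+\kappa v),\qquad\kappa>0.$$
This forces $P=0$ and then $v=0$, a contradiction. ∎

**(3.5)** *Proposition. — Let $I|I'$ occur at $b$, and let $\chi\in G$.*

(i) *If $b$ is a cusp, then $\min(\alpha,\beta)\le1$.*

(ii) *If $b\in B^\circ$, then $\min(\alpha,\beta)\le1+1/h$.*

*Proof.* Assume $\alpha,\beta>1$.

(i) On the fibre at $b$ there are $\lceil\alpha\rceil-1$ independent eigenforms that vanish on $C_{I'}$. Extend them to sections of $E_\chi$. In terms of a parameter $\lambda$ at $b$, their periods on $U'$ are $O(|\lambda\log\lambda|)$. Hence their limits in $F_\infty$ restrict to zero in $H^1(U')$.

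The kernel of restriction to $U'$ is stable under $\mathcal N$. By (1.2)(c), nearby fibres therefore carry $\lceil\alpha\rceil-1$ independent forms in $E_\chi$ that are exact on $U'$. This contradicts (3.4).

(ii) Each node $\xi$ of the fibre separates it into two parts. On the versal deformation, the block of the period map between these parts is $u_\xi M$, where $u_\xi$ is the smoothing parameter and $M$ is holomorphic. By Fay's formula ([Fa, Chapter III], [HN]), $M(0)$ is a nonzero multiple of $(\omega,\omega')\mapsto\omega(\xi)\omega'(\xi)$. This form is nonzero because all components have positive genus. Comparing with (1.2)(b), we see that the corresponding block of $\Pi$ is a multiple of $M(0)$, and that
$$\operatorname{ord}_b u_\xi=\operatorname{ord}_b z.\tag{3.5.1}$$

Let $\rho$ be the rank of the block of $\Pi$ from the $\chi$-forms on $C_I$ to $H^{0,1}(C_{I'})$. The nodes over $e$ form one $G$-orbit, so $\rho\le1$. Moreover $\rho=0$ unless some $\chi$-form on $C_I$ is nonzero at these nodes, which requires $\alpha\equiv1/h$.

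The kernel of this block gives $\lceil\alpha\rceil-1-\rho$ independent forms that are exact on $U'$. By (3.4), $\rho\ge\lceil\min(\alpha,\beta)\rceil-1\ge1$. Hence $\min(\alpha,\beta)=1+1/h$. ∎

**(3.6)** *Lemma. — Suppose every partition at a given cusp has a side $(c,-c)$. Let $k_0$ be the number of these pairs with $2c=0$, and $k_1$ the number of the others. Let $\chi$ be faithful.*

(i) *If $p,q\ge2$ and $k_0=0$, then $k_1\ge N-4$.*

(ii) *If $p,q\ge3$, then $k_0\ge N-6$ or $k_1\ge N-4$.*

(iii) *If the datum is $(4;1^4,2^{2k})$ and $k_0=k\geq 1$, then the four entries $1$ move.*

*Proof.* The tree is a star. Write the pairs as $x_j\pm\varepsilon_j$, where $\varepsilon_j\to0$ and the $x_j$ have distinct finite limits. By (1.2)(c) and the Picard–Lefschetz formula, we have exactly
$$\theta(\omega,\omega')=\sum_j c_j\oint_j\omega\oint_j\omega' ,$$
with constants $c_j\ne0$, the integrals being taken around the pairs.

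We shrink each loop to a segment and write the integral as a mean value. For a polynomial $R(x,y)$ of bidegree at most $(p-1,q-1)$ this gives
$$\theta(R)=\sum_j \mathbb E\big[(R\psi_j)(x_j+\varepsilon_jX,\;x_j+\varepsilon_jX')\big].\tag{3.6.1}$$
Here $\psi_j$ converges to a unit. The variables $X$ and $-X'$ are independent, with density proportional to $(1-t)^{-\mu}(1+t)^{\mu-1}$ on $[-1,1]$, where $\mu$ is the exponent at $x_j+\varepsilon_j$. We have $\mathbb E X=2\mu-1$, and $\mathbb EX^2=1/2$ if $\mu=1/2$.

By (2.2.1), $\theta$ vanishes on $R=(x-y)S$. If $\mu\ne1/2$, the $j$th term of (3.6.1) is a nonzero constant times $\varepsilon_j\big((S\psi_j)(x_j,x_j)+o(1)\big)$. If $\mu=1/2$, it is $\frac12\varepsilon_j^2\big((\partial_x-\partial_y)(S\psi_j)(x_j,x_j)+o(1)\big)$. Divide by the largest coefficient and pass to the limit. We obtain a nontrivial linear relation among these $k_0+k_1$ functionals of $S$.

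Suppose $p,q\ge3$ and $k_0\le N-7$. Test the relation on $S=(x-y)S_1$, where $S_1(x,x)$ is an arbitrary polynomial of degree at most $N-8$. This shows that it involves only the $k_1$ evaluations. Since $S(x,x)$ is an arbitrary polynomial of degree at most $N-6$, a relation among evaluations requires $k_1\ge N-4$. This proves (i) and (ii).

For (iii), suppose the four points are constant, and take $\chi=1$, so that $(p,q)=(k,k+2)$. Fix $j$, let $P=\prod_{i\ne j}(x-x_i-\varepsilon_i)$, and define $Q$ by $PQ=\prod_i((x-x_i)^2-\varepsilon_i^2)$. Then $\theta(P,Q)=0$.

Put $v_i=\varepsilon_i^2\psi_i(x_i,x_i)\prod_{l\ne i}(x_i-x_l)^2$. The $i$th term of (3.6.1) is asymptotic to $-v_i$ for $i\neq j$, and the $j$th term to $-v_j/2$. A normalized limit $v\ne0$ thus satisfies $\sum_iv_i=v_j/2$ for all $j$, which is impossible. ∎

## 4. Intersection numbers on a ruled surface

**(4.1)** In each reducible fibre of the family of pointed rational curves choose a component, the *root*, and contract the others. This gives a $\mathbb P^1$-bundle $X\to B$ with sections $D_i$. Put $b_i=D_i^2$ and $A=\sum b_i$. Let $I_e$ be the side of $e$ away from the root. Then
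$$D_i\cdot D_j=\tfrac12(b_i+b_j)=\sum_{e:\ i,j\in I_e}k_e\qquad(i\ne j).\tag{4.1.1}$$
Any sum of two or more $b_i$ is therefore nonnegative, and $A>0$. If $\mathsf f$ is the class of a fibre and $\mathsf h=-K_{X/B}/2$, then $\mathsf h^2=0$ and $D_i\equiv\mathsf h+\frac12b_i\mathsf f$.

The $i$th cotangent class has degree $\psi_i=-b_i+\sum_{e:\,i\in I_e}k_e$. It is positive. Indeed, if all roots contain the $i$th point, then $\psi_i=D_j\cdot D_l$ for all distinct $j,l\ne i$, and these numbers cannot all vanish.

Put $\alpha_e=\mu_{I_e}(\chi)$. The Grothendieck–Riemann–Roch formula for cyclic covers ([Chi], [Fe]) reads
$$2\deg E_\chi=\sum_i\mu_i(1-\mu_i)\psi_i-\sum_e k_e\langle\alpha_e\rangle\langle-\alpha_e\rangle.$$
Using (4.1.1) and (3.1.1), we rewrite it as
$$r_\chi\ell=\frac p2\sum_i\mu_ib_i-\sum_ek_e\sum_{j\ge1}(\alpha_e-j)_+.\tag{4.1.2}$$

**(4.2)** *Lemma. — Let $J$ be a set of indices that moves, and let $0\ne\nu\in\mathbb R^J$ have sum zero. Then some occurring partition $I|I'$, with at least two elements of $J$ on each side, has $\sum_{i\in I\cap J}\nu_i\ne0$.*

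*Proof.* Forget the points outside $J$. For the resulting family, (4.1.1) gives $\sum_ek_e(\sum_{I_e}\nu_i)^2=\sum_i\nu_i^2\psi_i>0$. ∎

**(4.3)** *Lemma. — Suppose $F_\chi$ has rank one. There are numbers $x_e\in[0,1]$ such that, for all $i\ne j$ in the support of $\chi$,*
$$\sum_ek_e\,\big(x_e-1_{I_e}(i)\big)\big(x_e-1_{I_e}(j)\big)=0.\tag{4.3.1}$$
*They have the following properties.*

(i) *If $\alpha_e\le1$ then $x_e=0$. If the other side has $\mu$-sum at most $1$, then $x_e=1$.*

(ii) *If $F_{-\chi}$ also has rank one, it gives the same numbers.*

(iii) *If all $x_e$ lie in $\{0,1\}$, the support of $\chi$ does not move.*

*Proof.* Let $\omega$ be a local flat section of $F_\chi$ of norm one. It is killed by $\mathcal N$, so it has no residues at the nodes. Its primitive is then locally bounded, and $\tilde\omega$ extends over the singular fibres of a regular semistable model.

The form $\Theta=\sqrt{-1}\,\tilde\omega\wedge\overline{\tilde\omega}$ is globally defined, closed and $G$-invariant, and $\Theta\wedge\Theta=0$. For $i$ in the support it vanishes on the curves over $D_i$, because their inertia group acts nontrivially on $\tilde\omega$. Let $x_e$ be its integral over $C_{I_e}$. Then (i) follows from the dimension formula in (3.3).

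On the stable family of rational curves, let $\mathsf e_e$ be $k_e$ times the sum of the components on the side $I_e$. These classes are mutually orthogonal, with $\mathsf e_e^2=-k_e$. The class of $\Theta$ descends, and after normalization it equals $\mathsf h+c\,\mathsf f-\sum x_e\mathsf e_e$ for some $c$. The left side of (4.3.1) is $\Theta\cdot D_i+\Theta\cdot D_j-\Theta^2$, which is zero.

In (ii), equation (3.1.2) gives $0=(\Theta-\Theta')^2=-\sum k_e(x_e-x'_e)^2$. In (iii), all terms of (4.3.1) are nonnegative and hence zero. So every partition has a side with at most one point of the support. ∎

**(4.4)** *Proposition. — Let $m\in\{2,3,4,6\}$. Suppose the roots are chosen so that each $I_e$ is either a pair, or a triple with $h_e=2$ lying over $B^\circ$. Then*
$$(N-4)(A-4\ell)\ \le\ 3\sum_{\text{pairs over }B^\circ}\frac{k_e}{h_e^2}+3\sum_{\text{triples}}k_e.\tag{4.4.1}$$

*Proof.* We first show that $\mathcal H\to\mathcal A_g$ is unramified. The smoothing parameters are detected by the off-diagonal blocks, as in (3.5). By (2.2), the moduli of a component with at least four branch points are detected by any character with full support and $p,q\ge1$. A faithful character works unless the datum of the component is $(4;1^4)$, $(6;1^2,2^2)$, $(6;1^4,2)$, $(6;1^6)$ or $(6;1^3,3)$. In the first four cases take $\chi=2$, and in the last take $\chi=3$.

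So $B^\circ\to Y'$ is étale, and $e(B^\circ)=-2\ell$. By (3.5.1), we have $k_e=h_e$ over $B^\circ$.

Let $\Delta$ be the sum of $\frac12\sum D_i$ and the fibres over the cusps. We use the inequality $(K_X+\Delta)^2\le3e_{\rm orb}(X,\Delta)$. It holds for log canonical pairs such that a multiple of $K_X+\Delta$ is effective [La, Theorem 0.1]. For our coefficients, $e_{\rm orb}$ weights a klt point by the inverse of the order of its local orbifold group, and every other point by zero. The singularities are as follows.

- A pair over $B^\circ$, not contained in a triple, gives two branches with contact of order $h_e$. The local group is dihedral of order $4h_e$.
- A triple gives a point that is log canonical but not klt. The double cover has a simple elliptic or a cusp singularity there.
- Along a fibre over a cusp the pair is log canonical, since at most two sections pass through any point.

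With $\sigma=N/2-2$ we obtain
$$(K_X+\Delta)^2=\sigma(4\ell+A/2),\qquad 0<e_{\rm orb}\le2\sigma\ell+\sum_{\text{pairs over }B^\circ}\frac1{4h_e}+\sum_{\text{triples}}\frac12.$$
If the square is positive, then $K_X+\Delta$ is big and the inequality applies. Otherwise the inequality is trivial. Rearranging gives (4.4.1). ∎

## 5. Proof of the main result: the possible degenerations

**(5.1)** *Assumptions.* Suppose a datum outside $\mathscr L$ admits a curve $Y$ as in (2.4). Choose such a datum with $m$ minimal. Then $N\ge5$.

Let $m'$ be a proper divisor of $m$, and suppose the indices with $a_i\not\equiv0\bmod m'$ move. The quotient covers of degree $m'$ give a non-constant isogeny factor. By (1.2) and minimality, the datum obtained by reduction modulo $m'$ lies in $\mathscr L$.

For even $m$ write $o=m/2$. Let $s$ be the number of entries equal to $o$, with $s=0$ for odd $m$. Let $J$ be the set of the remaining indices, and put $n=|J|$.

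**(5.2)** *Lemma. —* (i) *Every proper subgroup of $G$ misses at least three entries. In particular $n\ge3$ if $m>2$.*

(ii) *Some faithful $\chi$ has $p,q\ge1$.*

*Proof.* (i) Otherwise some subgroup $K\neq0$ of index $k\ge2$ misses exactly two entries. The quotient by $K$ is then rational. Our curves are thus $K$-covers of $\mathbb P^1$ with $N'=k(N-2)+\epsilon\ge6$ branch points, where $\epsilon$ counts those of the two entries with $ka_i\ne0$. By minimality this datum lies in $\mathscr L$.

If $|K|\in\{4,6\}$, then $N'\le7$, so $k=2$. But then $\epsilon=2$ and $N'\ge8$. If $|K|=3$, then $N'=6$ and our datum is $(6;2^3,3^2)$. If $|K|=2$, then $N'\le12$, which leaves
$$(4;1^2,2^3),\quad(4;1,3,2^4),\quad(4;1^2,2^5),\quad(6;2,4,3^4),\quad(6;1,2,3^3).$$

Only the last of these is outside $\mathscr L$. For it, (3.2)(ii) with $\chi=1$ shows that the four odd entries move. So there is a cusp, and $r=r_1+r_3+r_5=3$. Now regard the curves as hyperelliptic, with ten branch points. By (3.5)(i) and (3.3.1), the cusp consists of exactly three pairs. This contradicts (3.6)(ii).

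(ii) Otherwise the faithful eigenspaces are all definite, so their monodromy over $M_{0,N}$ is finite. By the classification of Lauricella systems with finite monodromy ([Sas], [CW]), for $N\ge5$ this happens only for $(6;1^4,2)$ and $(6;1^6)$.

For these data, a partition with two entries $1$ on each side has a side $(1,1)$ or $(1,1,1)$. It is not of compact type, and it violates (3.5)(i) for $\chi=4$ or $\chi=3$ respectively. So the entries $1$ do not move. This is absurd for $(6;1^6)$. For $(6;1^4,2)$ it contradicts (3.2)(ii) with $\chi=2$. ∎

**(5.3)** *Lemma. — A partition occurring over $B^\circ$ has a side $I$ whose entries generate $\langle a_I\rangle$, and which is either $(c,c)$ with $h$ odd, or $(c,o^k)$ with $h$ even and $k\geq1$.*

*Proof.* Let $I$ be a side that generates $K=\langle a_I\rangle$. If $h=2$, it consists of entries $o$. Assume $h\ge3$, and consider the characters with $\alpha\equiv2/h$. They all give the same $\alpha$. By (3.5)(ii), each has $\alpha=2/h$ or $\beta=2/h$.

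Suppose $K\ne G$. An entry whose class in $G/K$ has order $d\ge2$ contributes at least $(d-1)/2d\ge1/4$ to the average of $\beta$ over these characters. By (5.2)(i) the average is at least $3/4$, so $\alpha=2/h$. If $K=G$, we may assume $\alpha=2/h$ by symmetry.

For odd $h$ the character is injective on $K$, so $I=(c,c)$. For even $h$ its kernel on $K$ is $\{0,o\}$ and its values are multiples of $2/h$. So exactly one entry of $I$ differs from $o$. ∎

**(5.4)** *Lemma. — Every partition occurring at a cusp has a side $(c,-c)$.*

*Proof.* Suppose that $I|I'$ occurs at a cusp and has no such side.

*Step 1.* Let $\chi$ be faithful. Put $p_I=\lceil\mu_I(\chi)\rceil-1$ and $q_I=\lceil\mu_I(-\chi)\rceil-1$. Then $p_I+q_I$ equals $|I|-1$ if $h>1$ and $|I|-2$ if $h=1$, so it is positive. The same holds for $I'$. By (3.5)(i), $p_Iq_{I'}=q_Ip_{I'}=0$. After changing the sign of $\chi$ if necessary, we get $\mu_I,\mu_{I'}\le1$.

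If $h>1$, this gives $p=0$. As $\chi$ was arbitrary, that contradicts (5.2)(ii). Hence $h=1$ and $\mu_I=\mu_{I'}=1$. Both sides have at least three entries, so each contains at most one $o$. Thus $s\le2$, and $J$ moves.

Let $\Phi$ be the set of faithful $\chi$ with $p=1$. It contains exactly one element of each faithful pair $\pm\chi$. We have shown that all edges at cusps have $h=1$. Since $r_\chi=1$ for $\chi\in\Phi$, formula (3.3.1) shows that every cusp has a single edge. Both its sides have $\mu$-sum $1$.

Consider a partition over $B^\circ$ and $\chi\in\Phi$. One side has $1<\alpha<2$, and then $\beta>1$. So $\alpha=1+1/h$ by (3.5)(ii). Hence the only units modulo $h$ are $\pm1$. In particular, a side $(c,c)$ as in (5.3) has $c$ of order $3$.

*Step 2.* Suppose $\chi\ne\chi'$ lie in $\Phi$. Apply (4.2) to $\nu=\mu(\chi)-\mu(\chi')$ on $J$. By Step 1 and (5.3), the resulting partition has a side $(c,c)$ with $c$ of order $3$ and $\chi c\ne\chi'c$. So $3$ divides $m$, and $\Phi$ injects into $(\mathbb Z/3)^*$. This forces $m=12$.

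We may normalize so that $\Phi=\{1,5\}$ and $c=8$. The two entries $8$ lie on different sides of $I|I'$. Since both characters have $\mu$-sum $1$ on each side, both sides are $(8,1,3)$. Reduction modulo $4$ gives $(4;1^2,3^2)\notin\mathscr L$, a contradiction.

*Step 3.* So $m\in\{3,4,6\}$, and we may take $\Phi=\{1\}$. The sides $I,I'$ are partitions of the integer $m$ into at least three parts. For $m=3$ the datum is $(3;1^6)\in\mathscr L$.

If $m=6$ and one side is $(2,2,2)$, then (3.5)(i) with $\chi=2$ forces the other to be $(2,2,2)$ or $(1,2,3)$. This contradicts (5.2)(i). So for $m=4,6$ both sides contain odd entries, and $r_{m/2}=1$. By (3.2)(i) there are four or six odd entries.

Suppose there are six, so that $F_{m/2}$ has rank one. By (3.5), a partition with three odd entries on each side would lie over $B^\circ$ and have $h=2$. This is impossible because $s\le2$. By (4.3)(i) and (iii) the odd entries do not move, contrary to the occurrence of $I|I'$.

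So each side has exactly two odd entries. For $m=4$ the datum is $(4;1^4,2^2)\in\mathscr L$. For $m=6$ each side is $(1,2,3)$, $(1,1,4)$ or $(1,1,2,2)$. The last is excluded by reduction modulo $3$, and two sides $(1,2,3)$ give a datum in $\mathscr L$. Two cases remain.

*Step 4.* Suppose the sides are $(1,2,3)$ and $(1,1,4)$. By (3.3), some occurring partition separates two entries $1$ from the entries $2,4$. By (5.3) it occurs at a cusp, so it has the side $(2,4)$. At that cusp (3.3.1) gives $r_3=0$, whereas $r_3=1$.

Suppose both sides are $(1,1,4)$. Choose the roots to contain the last entry $4$. Then $b_1=\dots=b_5=-b_6=b>0$. Each $I_e$ is $(1,1,4)$ or $(1^4)$, and by (4.1.1) the total thicknesses are $2b$ and $2b/3$ respectively. Now (4.1.2) gives $\ell=b/3$ for $\chi=1$, and $\ell=4b/9$ for $\chi=2$. This is a contradiction. ∎

**(5.5)** *Proposition. — Every partition occurring over $B^\circ$ has a side in the following list:*

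- *$(c,c)$ with $c$ of order $3$;*
- *$(c,o)$ with $c$ of order $3$ or $4$;*
- *$(o,o,o)$;*
- *$(1,4)$ or $(1,4,4)$, if the datum is $(6;1,4,4,3^s)$.*

*Proof.* Suppose not, and take $I$ as in (5.3).

*Step 1: $h\ge3$.* Call an odd integer $j$ with $3\le j<h$ *large* if the characters with $\alpha\equiv j/h$ have $\alpha>1$. For $I=(c,o)$ this means $j<h/2$. In the other cases every such $j$ is large. Since $I$ is not in the list, $3$ is large. For large $j$, (3.5)(ii) gives $\beta=j/h$.

If $K=\langle a_I\rangle\ne G$, the averaging in (5.3) with $j=3$ forces exactly three entries outside $K$, each of order two in $G/K$. Their sum would be nonzero in $G/K$, which is impossible. So $h=m$. Normalize the datum by $a_{I'}=1$. Then
$$\sum_{i\in I'}[ja_i]=j\qquad\text{for all large }j.\tag{5.5.1}$$

Suppose $3\nmid m$. Then $I'$ is $(u,u,u)$ or $(u,2u)$, where $3u=1$.

- If $I'=(u,2u)$, then $I=(c,o^k)$ with $k\ge2$. For $m=4$ the side $I'$ is in the list. For $m\ge8$, equation (5.5.1) with $j=5$ forces $m=10$, and then it fails for $j=7$.
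- If $I'=(u,u,u)$, then $5$ is not large. So $m\in\{4,5\}$, or $m\in\{8,10\}$ and $I=(c,o)$. For $m=4$, (3.5)(ii) with $\chi=-1$ gives $k=2$. The resulting data are $(4;3^4,2^2)$ and $(5;2^5)$, which lie in $\mathscr L$, and $(8;3^4,4)$ and $(10;7^3,4,5)$. For the last two, $J$ does not move, by (5.3) and (5.4). This contradicts (3.2)(ii).

Suppose $3\mid m$. By (5.5.1) with $j=3$, all entries of $I'$ but one have order $3$. Also $5$ is large, and each of these entries contributes at least $m/3$ to (5.5.1). If $m>6$, it follows that $|I'|=2$ and $k\ge2$, and then that $m=12$ and $I'=(5,8)$. This fails for $j=7$.

So $m=6$, and after a change of sign $I'$ is $(2,3)$, $(1,2,2)$ or $(1,4)$. The first is in the list. For the second, (3.5)(ii) gives $k=2$, so the datum is $(6;1^2,2^2,3^2)\in\mathscr L$. For the third, the datum is $(6;1,4,4,3^s)$, which is allowed, or $(6;1,1,4,3^s)$ with $s$ even, which we treat in Step 3.

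*Step 2: $h=2$.* Here $I=(o^k)$ with $k\ge5$ odd. Applying (3.5)(ii) to $\chi=\pm1$ gives $|I'|\le3$. If $m=2$, then $I'$ is in the list. Otherwise $I'=J$, so $n=3$ and $s$ is odd.

Place the points of $J$ at $0,1,\infty$. Some other point is non-constant and meets all three. So for each $j\in J$ there occurs a partition with a side $(a_j,o^l)$, $l\geq1$. It lies over $B^\circ$, as $J$ contains no opposite entries. By Step 1, either $a_j$ has order $3$ or $4$, or the other side is $(c,c)$ with $c$ of order $3$, or $m=6$ and the other side is $\pm(1,4)$.

Three elements of order $3$ or $4$ cannot have sum $o$. So one of the last two alternatives occurs, and the datum is $(6;1,4,4,3^s)$. Then $I'$ is in the list.

*Step 3.* It remains to exclude $(6;1,1,4,3^s)$. By the above, every occurring partition has a side $(3,3)$, $(3,3,3)$, $(4,3)$ or $(1,4)$. None has an entry $1$ and an entry $3$ on each side. By (3.3), all cross-ratios of two entries $1$ and two entries $3$ are constant. So only the entry $4$ can be non-constant, contradicting (3.2)(ii). ∎

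## 6. Proof of the main result: the numerical contradiction

**(6.1)** For each edge choose a side as in (5.4) or (5.5), and orient the edge away from that side. The chosen sides have at most three elements, and triples occur only if $N\ge6$. So two chosen sides cannot both overlap and cover all indices. Each tree therefore has a unique sink, which we take as the root. The $I_e$ are then the chosen sides.

Write $A=A_J+A_o$, according to whether $i\in J$ or $a_i=o$. Let $T$ be the total thickness of the edges with $I_e=(o,o,o)$. By (4.1.1),
$$T\le(s-1)A_o/6,\quad\text{with equality if there are no cusps.}\tag{6.1.1}$$
The other total thicknesses used below are also read off from (4.1.1).

Fix a faithful $\chi$ with $1\le p\le q$. We claim that $r_\chi=p$ if $m>2$. Otherwise $F_\chi$ and $F_{-\chi}$ both have rank one, by (3.2)(i). By (4.3)(i) and (ii), $x_e=0$ whenever $I_e$ is a pair. Take $i\ne j$ in $J$. Each triple contains both or neither, so all terms of (4.3.1) are nonnegative. Hence every $x_e$ lies in $\{0,1\}$, contradicting (4.3)(iii).

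By (3.3.1), for $m>2$ a cusp therefore has exactly $p$ pairs, unless all points are paired.

**(6.2)** *The case $m=2$.* Here $N=2g+2\ge14$. There are no cusps, by (3.6)(ii). Formulas (4.1.2) and (6.1.1) give $r\ell=(g-1)A/12$. Since $r\ge g-1$ by (3.2)(i), we have $\ell\le A/12$. Now (4.4.1) gives $\frac23(N-4)\le\frac12(N-1)$, that is, $N\le13$. This is a contradiction.

**(6.3)** From now on $m>2$. We postpone $(6;1,4,4,3^s)$ to (6.8). Two sections can then meet only if their entries are $(c,-c)$, or $(c,c)$ with $c$ of order $3$, or $(c,o)$ with $c$ of order $3$ or $4$. By (4.1.1), at most one $b_i$ is negative, and a section with $b_i>0$ meets every section with $b_j\ge0$. We claim that one of the following holds.

(a) We have $b_j=0$ for all $j\in J$, and $n\le s+2$. Either $m=4$, or $m=6$ and all entries in $J$ have order $3$.

(b) We have $m\in\{3,6\}$, some entry of order $3$ has $b_j>0$, and at most one entry has order $6$.

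(c) The datum is $(4;1^3,3,2^s)$, with $b_1=b_2=b_3=0<b_4$.

Suppose first that no $j\in J$ has $b_j>0$. Then these $b_j$ all vanish and $J$ does not move, so $n\le s+2$ by (3.2)(ii). Some entry $o$ has $b_i>0$, so all entries in $J$ have order $3$ or $4$. If $m=12$, each of these orders occurs at least three times by (5.2)(i). Then $s\ge4$, and the reduction modulo $4$ is not in $\mathscr L$. So (a) holds.

Suppose next that $b_j>0$ for some $j\in J$, and put $c=a_j$. If $c$ has order $3$, all entries but at most one lie in $\{\pm c,o\}$, and (b) holds.

Otherwise the other sections with $b_i\ge0$ have entry $-c$, or possibly $o$ if $c$ has order $4$. In the latter case $m=4$ and $n\ge4$. In either case at least two of these sections have entry $-c$. They are disjoint, so they have $b_i=0$, and no $b_i$ is negative. Thus $t_j$ is the only non-constant point in $J$. If $c$ does not have order $4$, this contradicts (3.2)(ii). If it does, (3.2)(ii) with $\chi=2$ gives $n=4$, and (c) holds.

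**(6.4)** *The case $m=3$.* Let $u\ge v$ be the numbers of indices with $\mu_i=1/3$ and $\mu_i=2/3$. Let $A_1,A_2$ be the corresponding sums of the $b_i$. As the datum is not in $\mathscr L$, we have $p\ge2$. Formulas (4.1.2) and (4.4.1) read
$$\ell=\frac{A_1+2A_2}6-\frac{(v-1)A_2}{6p},\qquad (N-4)(A-4\ell)\le\frac{(u-1)A_1+(v-1)A_2}6.$$

If there is a cusp, (3.6)(i) gives $v\ge N-4$, so $u=v\in\{3,4\}$. Then $\ell=A/6$, and the inequality gives $3u\le7$, which is false.

If there is no cusp, sections of different types are disjoint. This forces $v\le1$ and $A_2\le0<A_1$, and hence $N\ge8$. Now $A-4\ell\ge A_1/3$, so the inequality gives $2(N-4)\le N-1$, which is false.

**(6.5)** *The case $m=4$.* Assume (6.3)(a). Then $A=A_o$, and $n\ge4$ is even. If $v$ indices have $\mu_j=3/4$, then $4p=n+2v+2s-4$.

A cusp would have $p\le s/2$ pairs. This forces $n=4$ and $v=0$, with all entries $o$ paired, contrary to (3.6)(iii). So there are no cusps. As $s\ge2$, some of the entries $o$ meet, and so $s\ge3$. We obtain $p\ell=(3n+2s-8)A/48$, and (4.4.1) becomes
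$$(n+s-4)\Big(1-\frac{3n+2s-8}{12p}\Big)\le\frac{3n}{32}+\frac{s-1}2.\tag{6.5.1}$$
Since $4p\ge n+2s-4$, this implies
$$(s-1)\Big(1+\frac{4n-16}{n+2s-4}\Big)\le\frac{9n}{16}.$$
For $6\le n\le s+2$, the left side is at least $s+1$ and the right side is smaller. For $n=4$ we get $s=3$. Then $p=2$, and (6.5.1) reads $7/4\le11/8$, which is false.

Assume (6.3)(c). Then $s$ is odd, and $A_o>0$ by (3.2)(ii). For $\chi=2$, formula (4.1.2) gives $\ell=b_4/4$. For $\chi=1$ it then gives
$$(s-1)b_4=2sA_o-8T.$$
This excludes $s=1$, and for $s\ge3$ it gives $b_4\le3A_o$. Now (4.4.1) yields
$$sA_o\le\tfrac3{32}(4A_o+sb_4)+\tfrac12(s-1)A_o\le\big(\tfrac{25}{32}s-\tfrac18\big)A_o,$$
which is false.

**(6.6)** *The case $m=6$, $n\ge4$.* By (5.2)(i) there are at least four odd entries. So $s\ge4$ in case (6.3)(a), and $s\ge3$ in case (6.3)(b).

Assume (a). Then $6p\ge2n+3s-6>3s$, so there are no cusps. We find $p\ell=(2n+s-4)A/24$. The right side of (4.4.1) is $(n/24+(s-1)/2)A$, and we obtain
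$$12(s-1)(2n+s-10)\le n(2n+3s-6).$$
For $n=4$ this reads $3(s-1)(s-2)\le3s+2$. For $5\le n\le s+2$ it implies $12s(s-1)\le(s+2)(5s-2)$. Both are false for $s\ge4$.

Assume (b). Then $J$ moves, so the reduction modulo $3$ is $(3;1^2,2^2)$, $(3;1^4,2)$ or $(3;1^6)$. Apply (4.1.2) to a character of order $3$ with $p=1$. For $n=4,6$ we get $\ell=A_J/6$. For $n=5$ we get $\ell=(A_J+b_j)/6$, where $j$ is the index with the exceptional residue.

In the latter case $D_j$ meets no other section in $J$. Indeed, it could do so only at a cusp, in a pair $(2,4)$. The faithful characters would then have $p,q\ge3$. But $k_1=1$ and $k_0\le s/2<N-6$, contradicting (3.6)(ii). Hence $b_j\le0$.

So $\ell\le A_J/6$ in all cases, and (4.4.1) gives
$$(n+s-4)\Big(\frac{A_J}3+A_o\Big)\le\Big(\frac{n-1}6+\frac s{24}\Big)A_J+\Big(\frac n{24}+\frac{s-1}2\Big)A_o.\tag{6.6.1}$$
For $n\ge4$ and $s\ge3$, both coefficients on the left exceed those on the right. This is a contradiction.

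**(6.7)** For $m=6$ and $n=3$, the datum is $(6;2^3,3^s)$ with $s\ge6$ even, or $(6;1,4,4,3^s)$ with $s\ge3$ odd. Consider the first. Here $p=s/2$ and
$$\ell=A_J/6+A_o/4-T/s.$$

If there are no cusps, the left side of (4.4.1) is
$$\frac{s-1}3A_J+\frac{2(s-1)^2}{3s}A_o.$$
The right side is that of (6.6.1) with $n=3$. For $s\ge6$, both coefficients on the left are again larger.

If there is a cusp, all entries $3$ are paired there. So $r_3=s/2-1$, and (4.1.2) for $\chi=3$ gives $\ell=A_o/4-T/(s-2)$. Comparing the two expressions for $\ell$, we get $A_J=T=0$. The only sides are then $(3,3)$ and $(2,3)$, with total thicknesses $(s-1)A_o/2$ and $3A_o/2$.

The bundle $F_{-1}$ has rank one. Sum (4.3.1) over all pairs of entries $3$. An edge with side $(3,3)$ contributes $k_e$. An edge with side $(2,3)$ contributes
$$k_e\Big(\tbinom s2x_e^2-(s-1)x_e\Big)\ge-\frac{s-1}{2s}\,k_e.$$
The sum is at least $(s-1)A_o\big(\frac12-\frac3{4s}\big)>0$, a contradiction.

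**(6.8)** Finally consider $(6;1,4,4,3^s)$. Take $\chi=-1$, so that $p=q=(s+1)/2$. There are no cusps, because a cusp has at most $(s-1)/2$ pairs.

The first section is disjoint from those with entry $3$. So the latter have a common self-intersection $b\ge0$, and $b_1=-b$. Let $u$ and $w$ be the total thicknesses of the sides $(1,4)$ and $(1,4,4)$. By (4.1.1), $b_2+b_3=2(b+u+2w)$ and $T=s(s-1)b/6$. The sides $(4,4)$ and $(4,3)$ have total thicknesses $b+u+w$ and $s(2b+u+2w)$. Formula (4.1.2) gives
$$A-4\ell=\frac{4b+2u+4w}3+\frac{2u/3+2w+2T}{p}.$$
The right side of (4.4.1) equals
$$\frac{b+u+w}3+\frac{u+s(2b+u+2w)}{12}+3w+3T.$$
Since $N-4=s-1\ge p$, the left side of (4.4.1) exceeds the right side by at least
$$\frac{7s-13}{12}\,u+\frac{7s-16}6\,w+\frac16\Big(7s-10+\frac{s(s-1)(s-7)}{s+1}\Big)b.$$
For odd $s\ge3$ all three coefficients are positive. As $A>0$, the numbers $u,w,b$ are not all zero, so (4.4.1) is violated.

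Hence no datum as in (5.1) exists, and the main theorem is proved. ∎

## References

[ACV] D. Abramovich, A. Corti, A. Vistoli, *Twisted bundles and admissible covers.* Comm. Algebra 31 (2003).

[Ch] J. Chen, *On the Coleman–Oort conjecture.* Preprint, arXiv:2612.29287.

[CLZ] K. Chen, X. Lu, K. Zuo, *Finiteness of hyperelliptic and superelliptic curves with CM Jacobians.* arXiv:1611.08477.

[Chi] A. Chiodo, *Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots.* Compositio Math. 144 (2008).

[CW] P. Cohen, J. Wolfart, *Algebraic Appell–Lauricella functions.* Analysis 12 (1992).

[CGP] D. Conti, A. Ghigi, R. Pignatelli, *Some evidence for the Coleman–Oort conjecture.* arXiv:2102.12349.

[dJN] J. de Jong, R. Noot, *Jacobians with complex multiplication.* In: Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89, Birkhäuser, 1991.

[Fa] J. Fay, *Theta functions on Riemann surfaces.* Lecture Notes in Math. 352, Springer, 1973.

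[Fe] M. Fedorchuk, *Cyclic covering morphisms on $\overline M_{0,n}$.* arXiv:1105.0655.

[FGP] P. Frediani, A. Ghigi, M. Penegini, *Shimura varieties in the Torelli locus via Galois coverings.* Int. Math. Res. Not. (2015); arXiv:1402.0973.

[HN] X. Hu, C. Norton, *General variational formulas for Abelian differentials.* Int. Math. Res. Not. (2020).

[IK] A. Iarrobino, V. Kanev, *Power sums, Gorenstein algebras, and determinantal loci.* Lecture Notes in Math. 1721, Springer, 1999.

[La] A. Langer, *Logarithmic orbifold Euler numbers of surfaces with applications.* Proc. London Math. Soc. 86 (2003).

[LZ] X. Lu, K. Zuo, *The Oort conjecture on Shimura curves in the Torelli locus of curves.* arXiv:1405.4751.

[Mo98] B. Moonen, *Linearity properties of Shimura varieties. I.* J. Algebraic Geom. 7 (1998).

[Mo10] B. Moonen, *Special subvarieties arising from families of cyclic covers of the projective line.* Doc. Math. 15 (2010).

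[Mo22] B. Moonen, *The Coleman–Oort conjecture: reduction to three key cases.* arXiv:2201.11971.

[Ro] J. Rohde, *Cyclic coverings, Calabi–Yau manifolds and complex multiplication.* Lecture Notes in Math. 1975, Springer, 2009.

[Sas] T. Sasaki, *On the finiteness of the monodromy group of the system of hypergeometric differential equations $(F_D)$.* J. Fac. Sci. Univ. Tokyo Sect. IA Math. 24 (1977).

[Sat] I. Satake, *Holomorphic imbeddings of symmetric domains into a Siegel space.* Amer. J. Math. 87 (1965).

[Ts] J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$.* Ann. of Math. 187 (2018).

[VZ] E. Viehweg, K. Zuo, *A characterization of certain Shimura curves in the moduli stack of abelian varieties.* J. Differential Geom. 66 (2004).
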